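\documentclass{amsart}
\usepackage{amssymb,amsthm}

\title{Confined discrete subgroups of products of simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{case}{Case}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Ibar}{\overline{\mathcal{I}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Hy{\mathbb{H}}

\begin{document}

\begin{abstract}
We show that an irreducible locally symmetric space of higher rank has
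finite volume if its injectivity radius is bounded above, and that only
finitely many such spaces obey a given bound. This settles the semisimple
form of a conjecture of Margulis, with no hypothesis of Property (T) and
none on limits of conjugates. The reducible case is reduced to rank one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $G$ be a connected semisimple Lie group with trivial center and no
compact factors, and let $X$ be its symmetric space.
\begin{question}\label{q:main}
For which discrete subgroups $\Lambda<G$ is there an upper bound on the
radius of a ball embedded in $\Lambda\backslash X$?
\end{question}
The group-theoretic form of this condition is that some compact subset of
$G\smallsetminus\{1\}$ meets every conjugate of $\Lambda$. Such a subgroup
is called \emph{confined}. Lattices are confined. In rank one there are many
other examples, including the fundamental group of an infinite cyclic cover
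of a closed hyperbolic surface. Margulis conjectured that a simple group of
rank at least $2$ has no confined discrete subgroups besides its lattices,
and Fr\k{a}czyk and Gelander proved this in \cite{FG}. (For a quantitative
version see \cite{GMSY}.)

If $G$ is a product, then any confined subgroup of one factor is confined in
$G$, so some irreducibility must be assumed. We call a discrete subgroup
\emph{irreducible} if it meets every proper normal subgroup of $G$
trivially. For lattices this is the usual notion. The semisimple form of
Margulis' conjecture is then that, in rank at least $2$, confined
irreducible subgroups are lattices.

The results on products in \cite{FG} assume Property (T). Bader, Gelander
and Levit \cite{BGL} replaced Property (T) by a spectral gap theorem for
products. They settled the analogous problem for subgroups of a given
irreducible lattice. For general discrete subgroups they proved the
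following, in which a \emph{conjugate limit} of $\Lambda$ is a Chabauty
limit of conjugates of $\Lambda$.

\begin{theorem}\label{t:bgl}\cite[Theorem 1.4]{BGL}
Suppose $G$ has real rank at least $2$, and let $\Lambda<G$ be discrete and
irreducible. If no conjugate limit of $\Lambda$ is contained in a proper
normal subgroup of $G$, then $\Lambda$ is a lattice.
\end{theorem}

Confinement says only that no conjugate limit is trivial. The stronger
hypothesis in Theorem \ref{t:bgl} is there because irreducibility does not
pass to limits (see Remark \ref{r:degenerate}). A limit lying in a rank one
factor can be confined without being a lattice. We show that for confined
groups this degeneration never happens, and so obtain the conjecture.

\begin{theorem}\label{t:main}
Suppose $G$ has real rank at least $2$. An irreducible discrete subgroup of
$G$ is confined if and only if it is a lattice.
\end{theorem}
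We make three remarks on the statement.
\begin{enumerate}
\item To our knowledge it was open already for
  $PSL(2,\R)\times PSL(2,\R)$.
\item It covers every discrete $\Lambda$ which projects densely to each
  proper normal subgroup $N$. Indeed, the discrete group $\Lambda\cap N$ is
  then normal in $N$, and so is trivial.
\item The proof uses Theorem \ref{t:bgl}. What is new is that its hypothesis
  on limits follows from confinement. The measure-theoretic counterpart of
  the problem is the Stuck--Zimmer conjecture, for which see \cite{SZ} and
  the recent paper \cite{MY}. We do not use \cite{MY}.
\end{enumerate}

Our argument applies as well to a sequence of distinct groups as to the
conjugates of one group. This gives a uniform statement.

\begin{theorem}\label{t:finite}
Suppose $G$ has real rank at least $2$, and let
$C\subset G\smallsetminus\{1\}$ be compact. Up to conjugacy, only finitely
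many irreducible discrete subgroups of $G$ have all their conjugates meeting
$C$.
\end{theorem}

\begin{corollary}\label{c:manifolds}
Suppose $X$ has rank at least $2$, and let $R>0$. Among the manifolds
$\Lambda\backslash X$ with $\Lambda<G$ discrete, torsion-free and
irreducible, all but finitely many contain an embedded ball of radius $R$.
The exceptions have finite volume.
\end{corollary}

\subsection{Reducible subgroups}
Without irreducibility, Theorem \ref{t:main} reduces Question \ref{q:main}
to subgroups of products of discrete groups of rank one.

\begin{theorem}\label{t:general}
Let $\Lambda<G$ be discrete and confined, and let $H$ be minimal among the
normal subgroups of $G$ for which $\Lambda\cap H$ is confined. Then one of
the following holds.
\begin{enumerate}
\item The rank of $H$ is at least $2$, and $\Lambda\cap H$ is an irreducible
  lattice in $H$.
\item Every simple factor $H_i$ of $H$ has rank one, the projection of
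  $\Lambda\cap H$ to $H_i$ is discrete and confined, and $\Lambda\cap H_i$
  is a nontrivial normal subgroup of that projection.
\end{enumerate}
\end{theorem}

\subsection{Horoballs and commutation}
The strategy has a parallel in Manning's work on actions of Chevalley groups
on hyperbolic spaces \cite{Manning}. There, distortion prevents root
elements from acting hyperbolically, commutation makes them share a fixed
point, and the action is found to have an invariant horoball. We use no
theorem of \cite{Manning}, but apply analogous mechanisms to limits of
irreducible groups.

Suppose $G=N\times M$, and that a limit contains a Zariski dense subgroup of
$N$. The approximating elements have tiny $M$--components, which we magnify
by conjugation. In the new limit they act nontrivially on the symmetric
space of $M$. However, every word in them is a limit of conjugates of
elements tending to $1$, so none acts hyperbolically. In fact they generate
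a unipotent group, which preserves a horoball. Such an action has a large
kernel, so the new limit again contains a Zariski dense subgroup of $N$.
Commutation with this subgroup prevents the limit from meeting $M$, and this
in turn forces its intersection with $N$ to be confined. The process can
therefore be repeated, and each repetition removes an element from a fixed
finite set. The method of conjugating in bounded steps is that of Kazhdan
and Margulis \cite{KM}.

\subsection{Outline}
Section \ref{s:prelim} fixes notation and collects standard facts. In
Section \ref{s:zariski} we locate a Zariski dense piece of any confined
discrete group. Section \ref{s:limits} contains the two arguments just
described. Theorems \ref{t:main} and \ref{t:finite} are proved in Section
\ref{s:rigidity}, and Theorem \ref{t:general} in Section \ref{s:rankone}.

\section{Preliminaries}\label{s:prelim}
\subsection{Factors and sizes}
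The group $G$ is a direct product of noncompact simple groups. Its normal
subgroups are the subproducts, which we call \emph{factors}. If
$G=N\times M$, we write $g=(g_N,g_M)$, and denote the projections by $\pr_N$
and $\pr_M$. Lie algebras are denoted by the corresponding German letters.

Fix a norm on each simple ideal of $\mf g$, and let $|\xi|$ be the largest
norm of a component of $\xi\in\mf g$.
\begin{definition}
The \emph{size} of $g\in G$ is
$\|g\|=\inf\{|\xi| : \exp\xi=g\}\in[0,\infty]$.
\end{definition}
Thus $\|g\|=\max\{\|g_N\|,\|g_M\|\}$. Fix $\epsilon_0>0$ so that $\exp$
embeds the closed ball of radius $\epsilon_0$. Then $\|\exp\xi\|=|\xi|$
whenever $|\xi|\leq\epsilon_0$. If $\Ad(h)$ and $\Ad(h^{-1})$ have norm at
most $b$, conjugation by $h$ changes sizes by a factor of at most $b$.

\subsection{Limits of subgroups}
The closed subgroups of $G$ form a compact metrizable space in the Chabauty
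topology. A sequence $\Lambda_n$ converges to $\Lambda$ if every element of
$\Lambda$ is a limit of elements $\gamma_n\in\Lambda_n$, and every
accumulation point of any sequence $\gamma_n\in\Lambda_n$ lies in $\Lambda$.
The sequence is \emph{uniformly discrete} if some neighborhood of $1$ meets
every $\Lambda_n$ trivially. In this case the limit is discrete, and any
compact set contains a bounded number of elements of $\Lambda_n$.

\begin{definition}
Let $C\subset G\smallsetminus\{1\}$ be compact. A subgroup is
\emph{$C$--confined} if each of its conjugates meets $C$.
\end{definition}
This condition is closed and invariant under conjugation. A subgroup of a
factor $N$ is confined in $G$ if and only if it is confined in $N$.

\begin{remark}\label{r:nss}
A nontrivial element of size at most $\epsilon_0$ has a power of size in
$[\epsilon_0/2,\epsilon_0]$. Hence if each conjugate of $\Lambda$ has a
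nontrivial element in a compact set $C'\subset G$, then $\Lambda$ is
$C$--confined for some $C$ depending only on $C'$. This remark reduces
Corollary \ref{c:manifolds} to Theorems \ref{t:main} and \ref{t:finite}.
\end{remark}

We need two classical theorems.
\begin{theorem}[Zassenhaus]\label{t:zass}\cite[Theorem 8.16]{Rag}
There is a neighborhood $\Omega$ of $1$ in $G$ so that, for every discrete
$\Gamma<G$, the set $\Gamma\cap\Omega$ lies in a connected nilpotent Lie
subgroup.
\end{theorem}

\begin{theorem}[Kazhdan--Margulis]\label{t:km}
\cite{KM}, \cite[Chapter XI]{Rag}
There are $\epsilon>0$ and a compact set $E\subset G$ with the following
property. For every discrete $\Gamma<G$ there is a $g\in E$ so that
\[|\Ad(g)\xi|\geq 2|\xi|\quad\text{whenever }|\xi|\leq\epsilon
\text{ and }\exp\xi\in\Gamma.\]
Moreover, there is a neighborhood of $1$ which meets some conjugate of each
discrete subgroup trivially.
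\end{theorem}
The first part is usually stated for a Euclidean norm and some expansion
constant $c>1$. Iterating it, with a smaller $\epsilon$, gives the constant
$2$ for any norm.

\subsection{Zariski density}
We give $G$ the real Zariski topology coming from the adjoint
representation. Let $\mc A$ be the linear span of $\Ad(G)$ in
$\mathrm{End}(\mf g)$.

\begin{lemma}\label{l:zariski}
A subgroup $\Delta<G$ is Zariski dense if and only if $\Ad(\Delta)$ spans
$\mc A$. In that case:
\begin{enumerate}
\item\label{z:open} Some finite subset of $\Delta$ generates a Zariski dense
  subgroup, and so does every small perturbation of that subset.
\item\label{z:derived} The centralizer of $\Delta$ is trivial, $\Delta$
  fixes no nonzero vector of $\mf g$, and every term of its derived series
  is Zariski dense.
\item\label{z:normal} The Zariski closure of a subgroup normalized by
  $\Delta$ is a factor.
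\item\label{z:discrete} If $\Delta$ is discrete, so is its normalizer.
\end{enumerate}
\end{lemma}
\begin{proof}
A Zariski dense subgroup clearly spans $\mc A$. Conversely, if
$\Ad(\Delta)$ spans $\mc A$, then every $\Delta$--invariant subspace of
$\mf g$ is an ideal. In particular this holds for the Lie algebra of the
Zariski closure of $\Delta$. If that ideal were proper, $\Delta$ would have
finite image in some simple factor. It would then preserve a Cartan
decomposition of the Lie algebra of that factor, whose summands are not
ideals.

Spanning $\mc A$ is an open condition involving finitely many elements,
which gives \eqref{z:open}. Parts \eqref{z:derived} and \eqref{z:normal}
follow from the corresponding properties of $G$. For \eqref{z:discrete}, an
element of the normalizer close enough to $1$ centralizes the finite set of
\eqref{z:open}, and so is trivial.
\end{proof}

\subsection{Expanding finite sets}
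\begin{lemma}\label{l:expand}
Let $M$ be a factor of $G$.
\begin{enumerate}
\item\label{e:group} For every finite $F\subset M\smallsetminus\{1\}$ there
  are $m_j\in M$ so that $m_jfm_j^{-1}\to\infty$ for all $f\in F$.
\item\label{e:algebra} For every $k$ there is a finite set $E\subset M$ so
  that, given $\xi_1,\ldots,\xi_k\in\mf m$, some $g\in E$ satisfies
  $|\Ad(g)\xi_i|\geq2|\xi_i|$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $A\in\mf m$ with $\ad A$ diagonalizable over $\R$ and nonzero on each
simple ideal of $\mf m$. Put $a_t=\exp(tA)$. In an eigenbasis, the
coordinates of $\Ad(a_t)\xi$ and the entries of $\Ad(a_tfa_{-t})$ have the
form $ce^{\lambda t}$. So as $t\to+\infty$ each of these paths stays bounded
or tends to infinity. The bounded ones correspond to a subspace
$\mf q\subset\mf m$ containing no nonzero ideal, and to a Zariski closed
subgroup $Q<M$ containing no nontrivial factor.

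For $f\neq1$ and $\xi\neq0$, the conditions $hfh^{-1}\in Q$ and
$\Ad(h)\xi\in\mf q$ therefore define proper analytic subsets of $M$. We take
$h$ outside the finitely many relevant subsets, and put $m_j=a_jh$. This
proves \eqref{e:group}. It also shows that any $k$ unit vectors are
simultaneously stretched by more than $2$ by some element of $M$. Since the
space of such $k$--tuples is compact, \eqref{e:algebra} follows.
\end{proof}

\section{Intersections with factors}\label{s:zariski}
We give two situations in which confinement passes from a group to its
intersection with a factor.

\begin{lemma}\label{l:descend}
Let $G=N\times M$, and let $\Lambda$ be $C$--confined. If $\pr_N(\Lambda)$
is discrete and $\Lambda\cap M=\{1\}$, then $\Lambda\cap N$ is
$C$--confined.
\end{lemma}
\begin{proof}
Only finitely many $\gamma\in\Lambda$ have $\gamma_N\in\pr_N(C)$. By Lemma
\ref{l:expand}, some $m\in M$ conjugates all their nontrivial
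$M$--components out of $\pr_M(C)$. An element of $m\Lambda m^{-1}\cap C$
must then have trivial $M$--component, so it belongs to $\Lambda\cap N$. The
same argument applies to every conjugate of $\Lambda$.
\end{proof}

Zariski density statements for confined groups also appear in
\cite{FG,BGL}. We prove the version we need directly.

\begin{proposition}\label{p:dense}
Let $\Lambda$ be discrete and confined, and let $H$ be a minimal factor for
which $\Lambda\cap H$ is confined. Then $H\neq\{1\}$, and $\Lambda\cap H$ is
Zariski dense in $H$.
\end{proposition}
\begin{proof}
The trivial group is not confined, so $H\neq\{1\}$. We may assume that $H=G$
and that $\Lambda$ is $C$--confined. Suppose $\Lambda$ is not Zariski dense.
If its Zariski closure has nontrivial unipotent radical, it lies in a proper
parabolic subgroup \cite{BT}. Otherwise the closure is reductive, and is
preserved by a Cartan involution of $G$ \cite{Mostow}. Call the resulting
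proper subgroup $L$.

Let $N$ be the largest factor contained in $L$, and write $G=N\times M$.
Then $L=N\times L'$, where $L'<M$ contains no nontrivial factor. We will
show that $\Lambda\cap N$ meets $C$. The argument applies equally to
$n\Lambda n^{-1}$ for $n\in N$. Thus $\Lambda\cap N$ is confined, contrary
to the minimality of $H$.

\begin{case}
$L$ is parabolic.
\end{case}
Write $L'=S\ltimes U$, where $U$ is the unipotent radical and $S$ is the
centralizer in $M$ of a one-parameter group $a_t$, chosen so that
$a_{-t}ua_t\to1$ uniformly on compact subsets of $U$ as $t\to+\infty$. An
element of $S$ acting trivially on $\mf u$ also acts trivially on the
opposite algebra $\mf u^-$, which is dual to $\mf u$. These two algebras
generate $\mf m$, because $L'$ contains no nontrivial factor. So $S$ acts
faithfully on $U$.

Suppose $f\in L'$ and $ufu^{-1}\in S$ for all $u\in U$. Projecting to $S$
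shows that $ufu^{-1}=f$ for all $u$, and so $f=1$. For $f\neq1$, the set of
$u$ with $ufu^{-1}\in S$ is therefore a proper analytic subset of $U$. Since
$\Lambda$ is countable, after conjugating by an element of $U$ we may assume
\[\Lambda\cap(N\times S)=\Lambda\cap N.\]
This conjugation does not change $\Lambda\cap N$.

Choose $\gamma_j\in\Lambda$ with $a_j\gamma_ja_{-j}\in C$. The $\gamma_j$
are bounded and their $U$--components tend to $1$. By discreteness a
subsequence is constant. Its value lies in $N\times S$, hence in $N$, and
hence in $C$.

\begin{case}
$L$ is preserved by a Cartan involution.
\end{case}
Let $\mf m=\mf k\oplus\mf p$ be the corresponding decomposition, and let $o$
be the corresponding point of the symmetric space of $M$. The orbit $Y=L'o$
is a closed totally geodesic subspace. Let $\mf p'$ be the orthogonal
complement of $\mf l'\cap\mf p$ in $\mf p$, and let $L'_0$ be the identity
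component of $L'$.

The subalgebra generated by $\Ad(L_0')\mf p'$ is normalized by $\mf l'$ and
by $\mf p'$. It is therefore normalized by $\mf p$, which generates $\mf m$,
and so it is an ideal. The complementary ideal meets $\mf p$ in a subspace
orthogonal to $\mf p'$. Hence that ideal lies in $\mf l'$, and is zero. It
follows that for $f\in M\smallsetminus\{1\}$ the equation
\begin{equation}\label{eq:fixed}
\Ad(l^{-1}fl)A=A
\end{equation}
defines a proper analytic set of pairs $(l,A)\in L_0'\times\mf p'$. Choose
$(l,A)$ so that \eqref{eq:fixed} fails for every nontrivial
$f\in\pr_M(\Lambda)$.

Put $g_t=l\exp(tA)$. The geodesic $g_to$ is orthogonal to $Y$ at $t=0$. For
$f\in L'$, the function $d_f(t)=d(fg_to,g_to)$ is convex. It has a minimum
at $0$, since projection to $Y$ is equivariant and does not increase
distances.

Choose $\gamma_j\in\Lambda$ with $g_j^{-1}\gamma_jg_j\in C$. Their
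$N$--components are bounded. By the previous paragraph, so are their
$M$--components. Some subsequence is thus equal to a fixed $\gamma$. For
$f=\gamma_M$, the convex function $d_f$ is bounded on $[0,\infty)$, and so
is constant there. As $d_f^2$ is analytic, $d_f$ is constant on $\R$. The
entries of $\Ad(g_t^{-1}fg_t)$ in an eigenbasis for $\ad A$ are then
exponentials which are bounded on $\R$, so they are constant. This gives
\eqref{eq:fixed}. Therefore $f=1$, and $\gamma\in\Lambda\cap N\cap C$.
\end{proof}

\section{Limits of irreducible subgroups}\label{s:limits}
In this section $G=N\times M$, with both factors nontrivial. Confinement
plays no part until the next section.

\begin{remark}\label{r:degenerate}
Conjugates of an irreducible group can converge to a Zariski dense subgroup
of $N$. Let $N=M=PSL(2,\R)$, and let $\langle s,t\rangle<N$ be a Schottky
group of rank two. The elements $s_j=t^jst^{-j}$, $j\in\Z$, freely generate
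a subgroup $\Delta$. Choose an injective homomorphism
$\rho\colon\Delta\to M$ with $\rho(s_j)\to1$ as $j\to+\infty$. Its graph
$\Lambda$ is discrete and irreducible, and
$t^{-j}\Lambda t^j\to\Delta$.
\end{remark}

\subsection{Commuting elements}
The first part of the next lemma is a familiar use of Theorem \ref{t:zass}.
The second part plays the role of the commutation argument in
\cite{Manning}.

\begin{lemma}\label{l:commute}
Let $\Lambda_n$ be discrete groups with $\Lambda_n\cap M=\{1\}$, and suppose
$\Lambda_n\to\Lambda$.
\begin{enumerate}
\item\label{c:unif} If $\pr_N(\Lambda)$ is Zariski dense in $N$, then the
  sequence $\Lambda_n$ is uniformly discrete.
\item\label{c:inj} If $\Lambda\cap N$ is Zariski dense in $N$, then
  $\Lambda\cap M=\{1\}$ and $\pr_N(\Lambda)$ is discrete.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $e_n\in\Lambda_n\smallsetminus\{1\}$ and $(e_n)_N\to1$. By
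hypothesis $(e_n)_N\neq1$. After passing to a subsequence we can write
\begin{equation}\label{eq:direction}
(e_n)_N=\exp(t_n\xi_n),\qquad 0<t_n\to0,\qquad
\xi_n\to\xi\in\mf n,\qquad|\xi|=1.
\end{equation}

If \eqref{c:unif} fails, there are such elements, along a subsequence, with
$e_n\to1$. By Lemma \ref{l:zariski} there is a finite set
$D\subset\Lambda$ so that the vectors $\Ad(\delta)\xi$, $\delta\in D$, span
a nonzero ideal of $\mf n$. For each $\delta\in D$ choose
$\delta_n\in\Lambda_n$ tending to $\delta$. For large $n$, the elements
$\delta_ne_n\delta_n^{-1}$ all lie in $\Omega$. By Theorem \ref{t:zass},
any iterated commutator of $r=\dim G+1$ of them is trivial.

The $N$--component of such a commutator is $\exp(t_n^r(\zeta+o(1)))$, where
$\zeta$ is the corresponding iterated bracket of vectors $\Ad(\delta)\xi$.
So all these brackets vanish, and the ideal is nilpotent. This is
impossible in a semisimple algebra.

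Now assume that $\Lambda\cap N$ is Zariski dense in $N$. By \eqref{c:unif}
it is discrete. It is normalized by $\pr_N(\Lambda)$, which is therefore
discrete by Lemma \ref{l:zariski}\eqref{z:discrete}. Suppose
$1\neq e\in\Lambda\cap M$. Choose $e_n\in\Lambda_n$ tending to $e$, and let
$\xi$ be as in \eqref{eq:direction}. If $\delta\in\Lambda\cap N$ is the
limit of $\delta_n\in\Lambda_n$, then
\[[\delta_n,e_n]\to[\delta,e]=1.\]
By uniform discreteness $\delta_n$ and $e_n$ commute for large $n$. Thus
$\Ad(\delta_n)\xi_n=\xi_n$ for large $n$, and $\Ad(\delta)\xi=\xi$. So all
of $\Lambda\cap N$ fixes $\xi$, contradicting Lemma
\ref{l:zariski}\eqref{z:derived}.
\end{proof}

\subsection{Horospherical limits}
The following proposition is the main step of the paper.

\begin{proposition}\label{p:slide}
Let $\Lambda$ be the limit of irreducible discrete subgroups $\Lambda_n$.
Let $W$ be a relatively compact open neighborhood of $1$ in $N$, and suppose
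that $\Lambda\cap W$ generates a Zariski dense subgroup of $N$. Then there
are $m_n\in M$ so that a subsequence of $m_n\Lambda_nm_n^{-1}$ converges to
a group $\Lambda'$ with the following properties:
\begin{enumerate}
\item $\Lambda'\cap N$ is Zariski dense in $N$.
\item $\Lambda'\cap W$ is a proper subset of $\Lambda\cap W$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{l:commute}, $\Lambda$ is discrete. We can thus choose
$0<\epsilon\leq\epsilon_0$ so that, with
$B=\{m\in M:\|m\|\leq\epsilon\}$,
\begin{equation}\label{eq:gap}
\Lambda\cap(\overline W\times B)\subset N.
\end{equation}
Let $D=(\Lambda\cap W)\smallsetminus\{1\}$, a nonempty finite set. For each
$\delta\in D$ choose $\delta_n\in\Lambda_n$ tending to $\delta$. Then
$(\delta_n)_M\to1$. By irreducibility, $(\delta_n)_M\neq1$ for large $n$.

\begin{claim}\label{cl:count}
There is a $k$ so that the following holds for all large $n$. If $m\in M$
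and $m(\delta_n)_Mm^{-1}\in B$ for all $\delta\in D$, then
$m\Lambda_nm^{-1}$ has at most $k$ elements in $W\times B$.
\end{claim}
\begin{proof}
Otherwise there is a sequence of such conjugates, with $n\to\infty$, for
which the number of elements in $W\times B$ tends to infinity. We may assume
that this sequence converges. Since $B$ is compact, the projection of its
limit to $N$ contains $D$. By Lemma \ref{l:commute}\eqref{c:unif} the
sequence is uniformly discrete, a contradiction.
\end{proof}

Let $E\subset M$ be the set given by Lemma \ref{l:expand}\eqref{e:algebra}
for this $k$. Choose $b\geq2$ bounding the norms of $\Ad(g^{\pm1})$ for
$g\in E$, and put $\eta=\epsilon/b^2$. Take $n$ so large that Claim
\ref{cl:count} applies, and so that
\[(\delta_n)_N\in W\quad\text{and}\quad0<\|(\delta_n)_M\|\leq\eta
\qquad\text{for all }\delta\in D.\]

We now conjugate $\Lambda_n$ repeatedly by elements of $E$, following each
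element of $\Lambda_n$ through the process. Its $N$--component never
changes. We call the size of its $M$--component its \emph{height}. As long
as every $\delta_n$ has height at most $\eta$, the current group has at most
$k$ elements in $W\times B$. We conjugate by some $g\in E$ which stretches
the logarithms of all their $M$--components by a factor of at least $2$.

For an element whose $N$--component lies in $W$, such a step has two
properties.
\begin{enumerate}
\item[(a)] A height of at most $b\eta$ is at least doubled. (The new
  logarithm has norm at most $b^2\eta\leq\epsilon_0$, so its norm is the new
  height.)
\item[(b)] A height greater than $\eta$ remains greater than $\eta$. (If it
  is at most $b\eta$, use (a). Otherwise it is divided by at most $b$.)
\end{enumerate}
By (a), after finitely many steps some $\delta_n$ has height greater than
$\eta$. We stop the first time this happens, and let $m_n$ be the total
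conjugating element. At that time every $\delta_n$ has height at most
$b\eta$.

Pass to a subsequence so that
\[m_n\Lambda_nm_n^{-1}\to\Lambda'\quad\text{and}\quad
m_n\delta_nm_n^{-1}\to(\delta,u_\delta)\in\Lambda'
\quad\text{for all }\delta\in D.\]
By the stopping rule, at least one $u_\delta$ is nontrivial.

\begin{claim}\label{cl:unipotent}
The elements $u_\delta$ generate a nilpotent group.
\end{claim}
\begin{proof}
Let $w$ be a word in the $u_\delta$, and let $w_n$ be the same word in the
$(\delta_n)_M$. Then $w_n\to1$ and $m_nw_nm_n^{-1}\to w$. The characteristic
polynomial is continuous and invariant under conjugation, so $\Ad(w)$ is
unipotent. A group of unipotent matrices is nilpotent, by Kolchin's theorem.
\end{proof}

By Claim \ref{cl:unipotent}, some term of the derived series of the group
generated by the $(\delta,u_\delta)$ lies in $N$. This term equals the
corresponding term for $\langle D\rangle$, which is Zariski dense in $N$ by
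Lemma \ref{l:zariski}\eqref{z:derived}. This proves the first assertion.

For the second, let $\gamma\in\Lambda'\cap W$. Write
$\gamma=\lim m_n\gamma_nm_n^{-1}$ with $\gamma_n\in\Lambda_n$. For large $n$
we have $(\gamma_n)_N\in W$, and the final height of $\gamma_n$ is at most
$\eta$. By (b), its initial height was at most $\eta$. A subsequence of the
$\gamma_n$ thus converges to an element of
$\Lambda\cap(\overline W\times B)$ whose $N$--component is $\gamma$. By
\eqref{eq:gap} this element is $\gamma$ itself. Hence
$\Lambda'\cap W\subset\Lambda\cap W$.

Finally, choose $\delta\in D$ with $u_\delta\neq1$. If $\delta$ belonged to
$\Lambda'$, so would $(1,u_\delta)$. But $\Lambda'\cap M=\{1\}$, by the first
assertion and Lemma \ref{l:commute}\eqref{c:inj}. The inclusion is therefore
proper.
\end{proof}

\section{Rigidity in higher rank}\label{s:rigidity}
Fix a compact set $C\subset G\smallsetminus\{1\}$. Let $\mc I$ be the set of
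all irreducible $C$--confined discrete subgroups of $G$, and let $\Ibar$ be
its Chabauty closure. Both sets are invariant under conjugation, and every
member of $\Ibar$ is $C$--confined. We first treat the discrete members.

\begin{proposition}\label{p:discrete}
Every discrete member of $\Ibar$ is Zariski dense and irreducible.
\end{proposition}
\begin{proof}
Say that a nontrivial factor $N$ is \emph{occupied} if $\Lambda\cap N$ is
Zariski dense in $N$ for some $\Lambda\in\Ibar$. It suffices to show that no
proper factor is occupied. Indeed, a discrete $\Lambda\in\Ibar$ is then
Zariski dense by Proposition \ref{p:dense}. If it met a proper factor
nontrivially, the Zariski closure of the intersection would be a proper
occupied factor, by Lemma \ref{l:zariski}\eqref{z:normal}.

Suppose then that $N$ is a minimal occupied factor, and that $N\neq G$.
Whenever $\Lambda\in\Ibar$ and $\Lambda\cap N$ is Zariski dense in $N$,
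Lemmas \ref{l:commute} and \ref{l:descend} show that $\Lambda\cap N$ is
discrete and $C$--confined. We may thus fix a relatively compact open
neighborhood $V$ of $1$ in $N$ for which
\[\mc F=\{\Lambda\in\Ibar : \Lambda\cap N\text{ is Zariski dense in }N,\
\Lambda\cap V=\{1\}\}\]
is nonempty.

\begin{claim}\label{cl:window}
There is a relatively compact open set $W\subset N$ containing $V$ so that
$\Lambda\cap W$ generates a Zariski dense subgroup of $N$ for every
$\Lambda\in\mc F$.
\end{claim}
\begin{proof}
Exhaust $N$ by an increasing sequence of relatively compact open sets
$W_j\supset V$, and suppose that $W_j$ fails for $\Lambda_j\in\mc F$. Pass
to a subsequence so that $\Lambda_j\to\Lambda_\infty\in\Ibar$ and
$\Lambda_j\cap N\to\Delta$. Then $\Delta\subset\Lambda_\infty\cap N$. It is
$C$--confined, and it is discrete because $\Delta\cap V=\{1\}$.

By Proposition \ref{p:dense}, $\Delta\cap H$ is Zariski dense in some
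nontrivial factor $H\subset N$. This factor is occupied, so $H=N$. By Lemma
\ref{l:zariski}\eqref{z:open}, the set $\Lambda_j\cap W_j$ then generates a
Zariski dense subgroup of $N$ for large $j$, a contradiction.
\end{proof}

Choose $\Lambda\in\mc F$ for which the finite set $\Lambda\cap W$ has as few
elements as possible. Proposition \ref{p:slide} gives $\Lambda'\in\Ibar$
with $\Lambda'\cap N$ Zariski dense in $N$ and
$\Lambda'\cap W\subsetneq\Lambda\cap W$. Since $V\subset W$, we have
$\Lambda'\in\mc F$. This contradicts the choice of $\Lambda$.
\end{proof}

Limits taken in a cusp are not discrete, and need one more argument.

\begin{proposition}\label{p:cusp}
No member of $\Ibar$ is contained in a proper factor.
\end{proposition}
\begin{proof}
Suppose that $\Lambda_n\in\mc I$ converge to $\Lambda\subset N$, where
$G=N\times M$ and $M\neq\{1\}$. By Proposition \ref{p:discrete}, $\Lambda$
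is not discrete. We will conjugate the $\Lambda_n$ by elements of $N$ to
obtain a discrete limit which meets $N$ nontrivially. This again contradicts
Proposition \ref{p:discrete}.

Let $E$ and $\epsilon$ be as in Theorem \ref{t:km}, and let $b\geq2$ bound
the norms of $\Ad(g^{\pm1})$ for $g\in E$. Decrease $\epsilon$ so that
$b\epsilon\leq\epsilon_0$, and put $\eta=\epsilon/b^2$. Consider the finite
sets
\[S_n=\{\gamma\in\Lambda_n\smallsetminus\{1\}:
\|\gamma_N\|\leq b\eta,\ \|\gamma_M\|\leq\eta\}.\]
The ratio $\|\gamma_M\|/\|\gamma\|$ tends to $0$ uniformly on $S_n$ as
$n\to\infty$. Otherwise, on raising suitable elements to powers of size in
$[\epsilon/2,\epsilon]$ and passing to a limit, we would find an element of
$\Lambda$ outside $N$. In particular, $\|\gamma_M\|\to0$ uniformly on $S_n$.
For large $n$, every $\gamma\in S_n$ also satisfies
\begin{equation}\label{eq:flat}
b\|\gamma_M\|\leq\|\gamma_N\|\leq\epsilon.
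\end{equation}

A \emph{step} replaces a discrete group $\Gamma$ by $g_N\Gamma g_N^{-1}$,
where $g\in E$ is given by Theorem \ref{t:km} for $\Gamma$. It leaves
$M$--components unchanged, and has the following two properties.
\begin{enumerate}
\item[(a)] If $\gamma\neq1$ satisfies \eqref{eq:flat}, then $\|\gamma_N\|$
  is at least doubled. Indeed, $g\gamma g^{-1}$ has size at least
  $2\|\gamma_N\|$, while its $M$--component has size at most
  $b\|\gamma_M\|\leq\|\gamma_N\|$.
\item[(b)] If $\|\gamma_M\|\leq\eta$ and $\|\gamma_N\|>b\eta$, the same is
  true after the step. This follows from (a) if $\|\gamma_N\|\leq\epsilon$.
  Otherwise $\|\gamma_N\|$ exceeds $b^2\eta$, and is divided by at most $b$.
\end{enumerate}

Fix a large $n$ and perform steps starting from $\Lambda_n$. By (b), a
nontrivial element which at some time has size at most $\eta$ must have
started in $S_n$. By (a) and (b), every element of $S_n$ has size greater
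than $b\eta$ from some time on. So there is a first time at which no
nontrivial element has size at most $\eta$. Let $\Lambda_n'$ be the group at
that time.

Since $\Lambda$ is not discrete, at least one step has been taken when $n$
is large. Thus $\Lambda_n'$ contains an element of size in $(\eta,b\eta]$
which started in $S_n$. The $M$--components of these elements tend to $1$.
Any limit of a subsequence of the $\Lambda_n'$ is therefore a discrete
member of $\Ibar$ containing a nontrivial element of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
A lattice is confined, since a quotient of finite volume cannot contain
arbitrarily large embedded balls. Conversely, let $\Lambda$ be discrete,
irreducible and $C$--confined. Every conjugate limit of $\Lambda$ belongs to
$\Ibar$. By Proposition \ref{p:cusp}, none lies in a proper normal subgroup.
So $\Lambda$ is a lattice by Theorem \ref{t:bgl}.
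\end{proof}

Given Proposition \ref{p:discrete}, finiteness follows by Wang's method
\cite{Wang}.

\begin{proof}[Proof of Theorem \ref{t:finite}]
Suppose that $\Lambda_n\in\mc I$ are pairwise nonconjugate. By Theorem
\ref{t:km} we may assume that they are uniformly discrete and converge to a
discrete group $\Gamma\in\Ibar$. By Proposition \ref{p:discrete} and Theorem
\ref{t:main}, $\Gamma$ is an irreducible lattice. Such a lattice is finitely
presented. It is also locally rigid: every homomorphism $\Gamma\to G$ close
to the inclusion is conjugate to it (see \cite{Weil} and
\cite[Chapter IX]{Margulis}).

Approximate a finite generating set of $\Gamma$ by elements of $\Lambda_n$.
By uniform discreteness, these satisfy the defining relations when $n$ is
large. After conjugation we may thus assume that $\Gamma<\Lambda_n$. Theorem
\ref{t:km} bounds the covolume of $\Lambda_n$ from below, so
$[\Lambda_n:\Gamma]$ is bounded. Hence $\Lambda_n$ normalizes a subgroup of
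bounded index in $\Gamma$. There are finitely many such subgroups. Each has
discrete normalizer, by the Borel density theorem and Lemma
\ref{l:zariski}\eqref{z:discrete}, and so has finite index in that
normalizer. This leaves only finitely many possibilities for $\Lambda_n$, a
contradiction.
\end{proof}

\section{Factors of rank one}\label{s:rankone}
We now drop the assumption of irreducibility.

\begin{proof}[Proof of Theorem \ref{t:general}]
Replace $G$ by $H$ and $\Lambda$ by $\Lambda\cap H$, and suppose that
$\Lambda$ is $C$--confined. By Proposition \ref{p:dense} it is Zariski
dense. Let $H_1,\ldots,H_k$ be the minimal factors which meet $\Lambda$
nontrivially, and put $\Lambda_i=\pr_{H_i}(\Lambda)$. By Lemma
\ref{l:zariski}, $\Lambda\cap H_i$ is Zariski dense in $H_i$, and the group
$\Lambda_i$, which normalizes it, is discrete.

For $i\neq j$ we have
\[[\Lambda\cap H_i,\Lambda\cap H_j]\subset\Lambda\cap H_i\cap H_j=\{1\}.\]
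By Zariski density $H_i$ and $H_j$ commute, and so meet trivially. The
projection of $\Lambda$ to $N=H_1\times\cdots\times H_k$ is discrete, and
$\Lambda$ meets the complementary factor trivially. Lemma \ref{l:descend}
and the minimality of $H$ give $N=G$.

Each $\Lambda_i$ is irreducible in $H_i$. For suppose that
$1\neq x\in\Lambda_i$ lies in a proper factor $H'$ of $H_i$. Some
$\delta\in\Lambda\cap H_i$ fails to commute with $x$. Then $[x,\delta]$ is a
nontrivial element of $\Lambda\cap H'$, contrary to the choice of $H_i$.

Each $\Lambda_i$ is also confined. Otherwise, by Remark \ref{r:nss}, we can
conjugate so that $\Lambda_i$ has no nontrivial element in $\pr_{H_i}(C)$.
Let $M$ be the factor complementary to $H_i$. For every $m\in M$, the
nonempty set $m\Lambda m^{-1}\cap C$ then lies in $M$. So $\Lambda\cap M$ is
confined, contrary to the minimality of $H$.

If every $H_i$ has rank one, we have the second alternative. If some $H_i$
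has rank at least $2$, then $\Lambda_i$ is an irreducible lattice by Theorem
\ref{t:main}. By Margulis' normal subgroup theorem
\cite[Chapter IV]{Margulis}, its infinite normal subgroup $\Lambda\cap H_i$
has finite index. Thus $\Lambda\cap H_i$ is an irreducible lattice in $H_i$.
It is confined, so $H=H_i$, and we have the first alternative.
\end{proof}

\begin{remark}
The second alternative can occur with more than one factor. Let
$\Gamma<PSL(2,\R)$ be the fundamental group of the thrice-punctured sphere.
Let $\chi\colon\Gamma\to\Z$ take the values $1$, $1$ and $-2$ on the three
peripheral loops, and put
\[\Lambda=\{(\gamma,\gamma')\in\Gamma\times\Gamma:
\chi(\gamma)=\chi(\gamma')\}.\]
This group meets each factor in $\ker\chi$. That kernel contains no
parabolic, so a horoball embeds in its quotient, and it is not confined.

Nevertheless $\Lambda$ is confined. Let $(x,x')\in\Hy^2\times\Hy^2$. If one
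coordinate lies over the thick part of $\Gamma\backslash\Hy^2$, it is moved a
bounded distance by a nontrivial commutator. Otherwise $x$ and $x'$ are
moved a bounded distance by primitive parabolics $p$ and $p'$. Then
$(p^{\chi(p')},(p')^{\chi(p)})$ is a nontrivial element of $\Lambda$ with
bounded displacement at $(x,x')$.
\end{remark}

Our proof uses compactness at several points, and gives no effective bounds.
For simple groups such bounds are obtained in \cite{GMSY}.

\begin{question}
Let $\Lambda<PSL(2,\R)\times PSL(2,\R)$ be discrete, irreducible and of
infinite covolume. How fast must the largest injectivity radius within
distance $r$ of a basepoint grow as $r\to\infty$?
\end{question}

\end{document}
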